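\documentclass[11pt,a4paper]{article}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\qed}{\hfill \ensuremath{\square}}
\newcommand{\pf}{\noindent {\sl Proof}. \ }
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}
\title{Inverse spectral problem and action-angle variables\\
for the half-wave maps equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

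\begin{abstract}
The Lax operator of the half-wave maps equation on the circle is a block Toeplitz
operator whose eigenvalues accumulate only at $1$ and $-1$. We solve the inverse
spectral problem for it. Maps of finite energy correspond bijectively to pairs of
interlacing sequences in $(-1,1)$, with a finite Blaschke product attached to each
term, subject to one summability condition. The flow translates each Blaschke product
at a constant speed, and for generic maps these coordinates are action-angle variables.
As an application, we show that a nonconstant traveling wave is orbitally stable if and
only if its degree is one.
\end{abstract}

\section{Introduction}

This paper concerns the complete integrability of the half-wave maps equation on the
circle $\T=\R/2\pi\mathbb{Z}$.

The equation was introduced in \cite{LS,ZS} in connection with minimal surfaces and
long-range spin chains. It reads
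\beq\label{hwm}
\p_t u = u\times |D|u, \qquad u(t,\cdot):\T\to\Sph\subset\R^3,
\eeq
where $|D|$ is the Fourier multiplier $|n|$. It is a Hamiltonian system, with energy
and symplectic form
\beq\label{ham}
\Ec(u)=\frac12\int_\T u\cdot|D|u, \qquad \omega(y,y')=\int_\T u\cdot(y\times y').
\eeq
Here $y,y'$ are tangent fields along $u$, and integrals over $\T$ are taken with respect
to $dx/2\pi$. The energy space is $H^{1/2}(\T;\Sph)$.

G\'erard and Lenzmann \cite{GL18} found a Lax pair for \eqref{hwm}. The Lax operator can
be taken to be a self-adjoint Toeplitz operator $A$ (see subsection \ref{sub:lax}), and
for maps of finite energy
\beq\label{polycomp}
A^2-I \ \mbox{ is compact}.
\eeq
Lenzmann \cite[Section 6]{Le} then listed three open problems: global well-posedness in
the energy space, stability of traveling waves, and a theory of complete integrability
built on the Lax pair. The first has been solved. Rational data on the line are treated
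in \cite{GL24}. A continuous flow on $H^{1/2}(\T;\Sph)$, with almost periodic orbits, is
constructed in \cite{GL26}, and for the energy space on the line we refer to \cite{TT}.
Concerning the third problem, the poles of rational solutions are known to obey a spin
Calogero--Moser system as long as they remain simple \cite{BKL,Ma}. To our knowledge, it
has not been known which spectra $A$ can have, which further data determine $u$, or
whether action-angle variables exist. The eigenvalues of $A$ are far from sufficient:
rational maps of degree $N$ depend on $4N+2$ real parameters, while $A$ has only $N$
eigenvalues in $(-1,1)$.

These questions have been answered for two scalar equations on the circle: for the cubic
Szeg\H{o} equation by G\'erard and Grellier \cite{GG12,GG17}, and for the Benjamin--Ono
equation by G\'erard and Kappeler \cite{GK}. There the Lax operator is compact or has
compact resolvent. Property \eqref{polycomp} is instead the one enjoyed by the
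Neumann--Poincar\'e operator of planar elasticity. Ando, Kang and Miyanishi \cite{AKM}
analyzed that operator by splitting the space according to the two accumulation points of
the spectrum, and related the convergence of the eigenvalues to regularity through the
compact operator $A^2-k_0^2I$, where $\pm k_0$ are the accumulation points.

We use \eqref{polycomp} in both directions. The eigenspace decomposition yields spectral
coordinates for $u$. Conversely, an operator with prescribed spectral coordinates
satisfies \eqref{polycomp} by construction, and we show that this compactness forces it
to be the Lax operator of a map into the sphere. The coordinates consist of two
interlacing sequences in $(-1,1)$, which may accumulate at $\pm1$, and one finite Blaschke
product for each term. We prove that they parametrize the whole energy space, with no
restriction on multiplicities (Theorem \ref{thm:inverse}), and that they linearize the
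flow (Theorem \ref{thm:flow}). For a generic map the Blaschke products are unimodular
constants $e^{-i\theta_s}$, and the pairs $(s,\theta_s)$ are action-angle variables
(Theorem \ref{thm:aa}). We also determine which traveling waves are orbitally stable
(Theorem \ref{thm:stab}). This answers Lenzmann's third problem, and his question on
traveling waves, on the circle. The equation on the line is not treated here.

Several ideas are borrowed. The use of two operators with interlacing spectra, and of
Blaschke products to describe multiple eigenvalues, comes from \cite{GG17}. Solving an
inverse problem by building an isometry and proving that it is a shift goes back to
\cite{MPT}; see also \cite{GPT}. The explicit formula \eqref{explicit} for the flow is due
to G\'erard and Lenzmann, and Lemma \ref{lem:pure} is a variant of their stability
principle \cite{GL26}. The new ingredients are a square root of the shift, which produces
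the second operator, and the determinant identity of Proposition \ref{prop:det}.

The plan is the following. Section \ref{sec:pre} recalls the Lax operator and defines the
spectral coordinates. Section \ref{sec:inv} solves the inverse problem, Section
\ref{sec:aa} treats the flow and the symplectic form, and Section \ref{sec:stab} treats
stability. We close with an example and some remaining questions.

\section{Preliminaries}\label{sec:pre}

\subsection{The Lax operator}\label{sub:lax}

We write $z=e^{ix}$. Let $\Hc$ be the Hardy space of all $f\in L^2(\T;\C^2)$ with
$\hat f(n)=0$ for $n<0$, and let $\Pi$ be the orthogonal projection onto $\Hc$. Let $S$ be
multiplication by $z$ on $\Hc$, and let $J:\C^2\to\Hc$ be the inclusion of the constants.
Inner products are linear in the first argument.

To a measurable map $u:\T\to\Sph$ we attach the matrix function
$$
U=u\cdot\sigma=\begin{bmatrix} u_3 & \bar w\\ w & -u_3\end{bmatrix}, \qquad w=u_1+iu_2,
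$$
where $\sigma$ is the vector of Pauli matrices. The matrices so obtained are exactly the
Hermitian ones with $U^2=I$ and trace zero, and \eqref{hwm} becomes
$\p_tU=-\frac i2[U,|D|U]$. For $f\in\Hc$ put
$$
Af=\Pi(Uf), \qquad Hf=(I-\Pi)(Uf).
$$
Then $A=A^*$, $\|A\|\le1$, and
\beq\label{basic}
S^*AS=A, \qquad I-A^2=H^*H, \qquad \mathrm{Tr}(I-A^2)=2\Ec(u).
\eeq
The symbol is recovered by $\hat U(n)=J^*S^{*n}AJ$ for $n\ge0$.

We use the following classical facts on the Hankel operator $H$ of a bounded Hermitian
symbol $U$ (see \cite{Pe}). It is compact if and only if $U\in VMO$. It is in the Schatten
class $S_p$, $0<p<\infty$, if and only if $U$ is in the Besov space $B^{1/p}_{p,p}$. It has
finite rank if and only if $U$ is rational in $z$. We denote by $\Vc$ the set of $VMO$ maps
from $\T$ to $\Sph$. It contains the energy space.

For $u\in\Vc$ the operator $A$ is polynomially compact, like the operator studied in
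\cite{AKM}. The space $\Hc$ is the orthogonal sum of the eigenspaces of
the compact operator $I-A^2$, and on each of them $A^2$ is a scalar. Hence $A$ has an
orthonormal basis of eigenvectors. Its eigenvalues in $(-1,1)$ have finite multiplicity and
can accumulate only at $\pm1$, which may also be eigenvalues.

If $u_k\to u$ in measure, then the Lax operators converge strongly. If $u_k\to u$ in
$H^{1/2}$, then the Hankel operators also converge in norm. We also need first order
perturbation theory \cite[Chapters II and VII]{Ka}. Let
$A_\epsilon=A+\epsilon A'+O(\epsilon^2)$ be self-adjoint, and let $s$ be an isolated
eigenvalue of $A$ with finite rank eigenprojection $P$. Then the Riesz projections
$P_\epsilon$ of $A_\epsilon$ for a small circle around $s$ satisfy
\beq\label{kato}
P_\epsilon\to P, \qquad \epsilon^{-1}(A_\epsilon-s)P_\epsilon\to PA'P \qquad\mbox{in norm}.
\eeq

We now introduce the second operator. Let $e=(1,0)^\top$, and let $R$ be multiplication on
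$\Hc$ by the matrix
$$
\begin{bmatrix}0&z\\1&0\end{bmatrix}.
$$
Then $R^2=S$, $R$ is an isometry onto $e^\perp$, and $\{R^ke\}_{k\ge0}$ is the standard basis
of $\Hc$. The operator $\tilde A=R^*AR$ satisfies $R^*\tilde AR=A$. It is the Lax operator of
the map $\tilde u$ defined by
\beq\label{tilde}
\tilde u_3=-u_3, \qquad \tilde w=\bar z\bar w .
\eeq
The point $\tilde u(x)$ is the image of $u(x)$ under a rotation which depends only on $x$. So
the involution $u\mapsto\tilde u$ preserves $\Vc$ and $\omega$, and it is a homeomorphism of
the energy space.

\begin{prop}\label{prop:det}
For $\lambda\in\C\setminus[-1,1]$,
$$
\la(A-\lambda)^{-1}e,e\ra\,\la(\tilde A-\lambda)^{-1}e,e\ra=\frac1{\lambda^2-1}.
$$
\end{prop}

\pf
Let $F$ be the matrix function with columns $F_1=(A-\lambda)^{-1}e$ and
$F_2=(A-\lambda)^{-1}Re$, and let
\beq\label{weyl}
M(\lambda)=\hat F(0)=J^*(A-\lambda)^{-1}J .
\eeq
Then $(U-\lambda)F=I+G$, where $G\in L^2$ has only negative frequencies. Taking determinants
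gives $(\lambda^2-1)\det F=\det(I+G)$. The mean of $\det F$ is $\det M$, and that of
$\det(I+G)$ is $1$. Hence $\det M=(\lambda^2-1)^{-1}$.

The vector $f=M_{11}F_2-M_{12}F_1$ is orthogonal to $e$, so $f=Rg$ for some $g$. We have
$(\tilde A-\lambda)g=R^*(A-\lambda)f=M_{11}e$. Therefore
$$
M_{11}\la(\tilde A-\lambda)^{-1}e,e\ra=\la g,e\ra=\la f,Re\ra=\det M ,
$$
and $M_{11}=\la(A-\lambda)^{-1}e,e\ra$. \qed

\subsection{Chains and their spectral data}\label{sub:chain}

The index $\nu\in\{0,1\}$ is read modulo $2$. A \emph{chain} consists of Hilbert spaces
$\Hc_\nu$, self-adjoint operators $A_\nu$ on $\Hc_\nu$ with $\|A_\nu\|\le1$, unit vectors
$e_\nu\in\Hc_\nu$, and isometries $R_\nu$ from $\Hc_{\nu+1}$ onto $e_\nu^\perp$, such that
\begin{itemize}
\item[(C1)] $R_\nu^*A_\nu R_\nu=A_{\nu+1}$;
\item[(C2)] $I-A_\nu^2$ is compact;
\item[(C3)] the functions $m_\nu(\lambda)=\la(A_\nu-\lambda)^{-1}e_\nu,e_\nu\ra$ satisfy
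$m_0m_1=(\lambda^2-1)^{-1}$.
\end{itemize}
Two chains are \emph{equivalent} if a pair of unitary operators carries all these objects of
one chain to those of the other. A chain is \emph{pure} if the isometry $S_0=R_0R_1$ satisfies
$\bigcap_nS_0^n\Hc_0=\{0\}$. By Proposition \ref{prop:det}, each $u\in\Vc$ has a pure chain,
given by $\Hc_\nu=\Hc$, $A_0=A$, $A_1=\tilde A$, $e_\nu=e$ and $R_\nu=R$.

Consider any chain. Let $E_\nu(s)=\ker(A_\nu-s)$, let $P_\nu(s)$ be the orthogonal projection
onto it, and let $\mu_\nu$ be the spectral measure of $e_\nu$. Put
$$
q_{\nu+1}=R_\nu^*A_\nu e_\nu\in\Hc_{\nu+1}, \qquad c_\nu=\la A_\nu e_\nu,e_\nu\ra .
$$
Since $R_\nu R_\nu^*=I-\la\cdot,e_\nu\ra e_\nu$, condition (C1) gives
\beq\label{comm}
A_\nu R_\nu g=R_\nu A_{\nu+1}g+\la g,q_{\nu+1}\ra e_\nu .
\eeq
The two terms on the right are orthogonal. So, for each $s\in[-1,1]$, $R_\nu^*$ restricts to a
unitary operator
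\beq\label{rnu}
r_\nu(s):E_\nu(s)\cap e_\nu^\perp\longrightarrow E_{\nu+1}(s)\cap q_{\nu+1}^\perp .
\eeq

Write $(A_\nu-\lambda)^{-1}e_\nu=m_\nu e_\nu+R_\nu g$, apply $A_\nu-\lambda$, and compare the
components in $e_\nu^\perp$ and along $e_\nu$. This yields the Schur complement formulas
\begin{align}
R_\nu^*(A_\nu-\lambda)^{-1}e_\nu&=-m_\nu(\lambda)(A_{\nu+1}-\lambda)^{-1}q_{\nu+1},\label{schur1}\\
-1/m_\nu(\lambda)&=\lambda-c_\nu+\la(A_{\nu+1}-\lambda)^{-1}q_{\nu+1},q_{\nu+1}\ra.\label{schur2}
\end{align}
They hold for the compression of any bounded self-adjoint operator to the orthogonal
complement of a unit vector. On the other hand, (C3) gives
\beq\label{schur3}
-1/m_\nu(\lambda)=(1-\lambda^2)m_{\nu+1}(\lambda)
=\lambda+\int t\,d\mu_{\nu+1}(t)+\int\frac{(1-t^2)\,d\mu_{\nu+1}(t)}{t-\lambda}.
\eeq
Comparing \eqref{schur2} with \eqref{schur3}, we find that $q_\nu$ has spectral measure
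$(1-t^2)\mu_\nu$. Thus
\beq\label{norms}
\|P_\nu(s)e_\nu\|^2=\mu_\nu(\{s\}), \qquad \|P_\nu(s)q_\nu\|^2=(1-s^2)\mu_\nu(\{s\}).
\eeq

We call $X\subset(-1,1)$ \emph{admissible} if it is a union of open intervals with disjoint
closures, only finitely many of which meet any compact subset of $(-1,1)$. The empty set and
$(-1,1)$ are allowed. Let $\Sigma_0$ be the set of right endpoints and $\Sigma_1$ the set of
left endpoints, counting only those in $(-1,1)$. These two sets interlace. We put
$\Sigma=\Sigma_0\cup\Sigma_1$, $X_0=X$ and $X_1=(-1,1)\setminus\overline X$.

\begin{lem}\label{lem:X}
For any chain, the set $X$ of points in $(-1,1)$ at which $m_0$ is finite and positive is
admissible, and
\beq\label{exp}
m_\nu(\lambda)=\frac1{1-\lambda}\exp\int_{X_{\nu+1}}\frac{dt}{t-\lambda}.
\eeq
Conversely, for any admissible $X$, the functions \eqref{exp} satisfy {\rm (C3)}, define the
same set $X$, and have the form $\int(t-\lambda)^{-1}d\mu_\nu(t)$. Here $\mu_\nu$ is a
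probability measure concentrated on $\Sigma_\nu\cup\{\pm1\}$ which has an atom at each point of
$\Sigma_\nu$. The measures $\mu_0$ and $\mu_1$ have no common atom.
\end{lem}

\pf
By (C2), $m_0$ is meromorphic off $\pm1$, and its derivative is positive at its regular real
points. So in $(-1,1)$ it changes sign upward at each zero and downward at each pole, and $X$ is
admissible. In the upper half-plane, $\arg m_0-\arg(1-\lambda)^{-1}$ is a bounded harmonic
function. Its boundary values are $\pi$ on $X_1$ and $0$ almost everywhere else, and
$(1-\lambda)m_0\to1$ at infinity. This proves \eqref{exp} for $\nu=0$. Since
\beq\label{interval}
\exp\int_a^b\frac{dt}{t-\lambda}=\frac{b-\lambda}{a-\lambda},
\eeq
the product of the two functions \eqref{exp} is $(\lambda^2-1)^{-1}$, and the case $\nu=1$
follows.

Conversely, the argument of \eqref{exp} in the upper half-plane is $\pi$ times the harmonic
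measure of $X_{\nu+1}\cup(1,\infty)$, and $m_\nu\sim-1/\lambda$ at infinity. So $m_\nu$ is the
Cauchy transform of a probability measure, and it is positive on $X_\nu$ and negative on
$X_{\nu+1}$. By \eqref{interval} it is meromorphic off $\pm1$, real on the real axis, and its
poles are the points of $\Sigma_\nu$. Finally, a common atom $s$ would give
$|m_0m_1|(s+iy)\ge cy^{-2}$ with $c>0$, contrary to (C3). \qed

\medskip

Let $s\in\Sigma_\nu$. By \eqref{norms}, the vectors $P_\nu(s)e_\nu$ and $P_\nu(s)q_\nu$ are
nonzero, while $P_{\nu+1}(s)e_{\nu+1}=P_{\nu+1}(s)q_{\nu+1}=0$. Let $\hat e$ and $\hat q$ be the
unit vectors in the directions of the first two. By \eqref{rnu}, $r_{\nu+1}(s)r_\nu(s)$ is a
unitary map from $E_\nu(s)\ominus\hat e$ onto $E_\nu(s)\ominus\hat q$. We extend it to operators
$C$ and $W$ on $E_\nu(s)$ by $C\hat e=0$ and $W\hat e=\hat q$, and define
\beq\label{Psi}
\Psi_s(\zeta)=\la(I-\zeta C)^{-1}\hat q,\hat e\ra .
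\eeq
The operator $W=C+\la\cdot,\hat e\ra\hat q$ is unitary, and the resolvent identity gives
$\la(I-\zeta W)^{-1}\hat e,\hat e\ra=(1-\zeta\Psi_s(\zeta))^{-1}$. If $\rho$ is the spectral
measure of $\hat e$ for $W$, this reads
\beq\label{clark}
\frac{1+\zeta\Psi_s(\zeta)}{1-\zeta\Psi_s(\zeta)}=\int\frac{1+\zeta\eta}{1-\zeta\eta}\,d\rho(\eta).
\eeq
It is classical that \eqref{clark} is a bijection between probability measures on the unit circle
with exactly $n$ points in their support and Blaschke products $\Psi_s$ of degree $n-1$ (see
\cite{Cl}). Degree zero means a unimodular constant.

The \emph{spectral data} of the chain are $(X,\{\Psi_s\}_{s\in\Sigma})$. It is convenient to put
$$
\Theta_s(\zeta)=\begin{cases}\zeta\Psi_s(\zeta), & s\in\Sigma_0,\\ \Psi_s(\zeta), & s\in\Sigma_1,\end{cases}
\qquad d_s=\deg\Theta_s .
$$

\section{Inverse spectral problem}\label{sec:inv}

Let $\mathcal D$ be the set of all pairs $(X,\{\Psi_s\}_{s\in\Sigma})$ in which $X$ is admissible
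and the $\Psi_s$ are arbitrary finite Blaschke products. For $u\in\Vc$, let $\Phi(u)$ be the
spectral data of its chain. The goal of this section is the next theorem.

\begin{thm}\label{thm:inverse}
The map $\Phi:\Vc\to\mathcal D$ is a bijection. We have $\dim\ker(A-s)=d_s$ for $s\in\Sigma$, and
$A$ has no eigenvalue in $(-1,1)\setminus\Sigma$. In particular,
\beq\label{energy}
\Ec(u)=\frac12\sum_{s\in\Sigma}d_s(1-s^2),
\eeq
and $\Phi$ maps $H^{1/2}(\T;\Sph)$ bijectively onto the data for which this sum is finite.
\end{thm}

Thus every discrete closed subset of $(-1,1)$, with any finite multiplicities, is the spectrum in
$(-1,1)$ of some Lax operator. The rates of convergence to $1$ and to $-1$ can be prescribed
independently. By the facts recalled in subsection \ref{sub:lax}, $u\in B^{1/p}_{p,p}$ if and only
if $\sum d_s(1-s^2)^{p/2}<\infty$, and $u$ is rational if and only if $\Sigma$ is finite.

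\subsection{Local data}

Fix an admissible set $X$, and let $\mu_\nu$ be the measures of Lemma \ref{lem:X}. A \emph{local
datum} at $s\in[-1,1]$ consists of
\begin{itemize}
\item Hilbert spaces $E_0,E_1$, of finite dimension if $|s|<1$;
\item vectors $e_\nu(s),q_\nu(s)\in E_\nu$ whose squared norms are $\mu_\nu(\{s\})$ and
$(1-s^2)\mu_\nu(\{s\})$;
\item unitary maps $r_\nu:E_\nu\cap e_\nu(s)^\perp\to E_{\nu+1}\cap q_{\nu+1}(s)^\perp$.
\end{itemize}
Equivalence again means unitary equivalence. By \eqref{rnu} and \eqref{norms}, a chain with set
$X$ has a local datum at every $s$, with $e_\nu(s)=P_\nu(s)e_\nu$ and $q_\nu(s)=P_\nu(s)q_\nu$.

\begin{lem}\label{lem:local}
Two chains with set $X$ are equivalent if their local data are equivalent at every $s$. Every
family of local data with $E_0=E_1=\{0\}$ for $s\notin\Sigma\cup\{\pm1\}$ comes from a chain with
set $X$.
\end{lem}

\pf
For $f\in\Hc_\nu$ let $Z(f)$ be the cyclic subspace of $A_\nu$ generated by $f$. Since $A_\nu$ has
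a basis of eigenvectors,
\beq\label{split}
\Hc_\nu=Z(f)\oplus\bigoplus_s\big(E_\nu(s)\cap f^\perp\big).
\eeq
Given two chains with equivalent local data, take the direct sums of the local unitary operators.
They intertwine the $A_\nu$ and match the vectors $e_\nu$ and $q_\nu$. They intertwine the
$R_\nu^*$ on each $E_\nu(s)\cap e_\nu^\perp$ by assumption, and on $Z(e_\nu)$ by \eqref{schur1}. By
\eqref{split} the chains are equivalent.

Now let a family of local data be given. Let $\Hc_\nu$ be the direct sum over $s$ of the spaces
$E_\nu$, let $A_\nu$ be multiplication by $s$, and put $e_\nu=\sum e_\nu(s)$ and
$q_\nu=\sum q_\nu(s)$. Then $e_\nu$ has spectral measure $\mu_\nu$, so (C3) holds. Condition (C2)
holds because $\Sigma$ accumulates only at $\pm1$.

Let $A'$ be the compression of $A_\nu$ to $Z(e_\nu)\ominus e_\nu$, and let
$q'=A_\nu e_\nu-c_\nu e_\nu$. The vector $q'$ is cyclic for $A'$, because its cyclic subspace
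together with $e_\nu$ spans a subspace invariant under $A_\nu$. By \eqref{schur2}, applied to this
compression, and \eqref{schur3}, the spectral measure of $q'$ is $(1-t^2)\mu_{\nu+1}$. This is also
the spectral measure of $q_{\nu+1}$. Hence there is a unitary operator from $Z(q_{\nu+1})$ onto
$Z(e_\nu)\ominus e_\nu$ which intertwines $A_{\nu+1}$ with $A'$ and sends $q_{\nu+1}$ to $q'$.

Define $R_\nu$ to be this operator on $Z(q_{\nu+1})$, and to be $r_\nu^{-1}$ on each
$E_{\nu+1}(s)\cap q_{\nu+1}^\perp$. By \eqref{split}, $R_\nu$ is an isometry onto $e_\nu^\perp$. It
satisfies (C1) and $R_\nu^*A_\nu e_\nu=q_{\nu+1}$, so the chain has the given local data. \qed

\medskip

We call a local datum \emph{reduced} if there is no nonzero $f\in E_0$ for which all of
$r_0f,\ r_1r_0f,\ r_0r_1r_0f,\dots$ are defined. Since the $r_\nu$ are injective, the condition is
unchanged if the indices $0$ and $1$ are exchanged.

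\begin{lem}\label{lem:reduced}
\begin{itemize}
\item[{\rm (i)}] If $s\in\Sigma_\nu$, then \eqref{Psi} is a bijection from the equivalence classes
of reduced local data at $s$ onto the finite Blaschke products. Moreover,
$\dim E_\nu=\deg\Psi_s+1$ and $\dim E_{\nu+1}=\deg\Psi_s$.
\item[{\rm (ii)}] If $s\notin\Sigma$, there is exactly one class of reduced local data at $s$. For
$|s|<1$ it has $E_0=E_1=\{0\}$.
\end{itemize}
\end{lem}

\pf
(i) Use $r_\nu$ to identify $E_{\nu+1}$ with $E_\nu\ominus\hat e$. The datum is then the same thing
as the triple $(E_\nu,\hat e,W)$, in which $W$ can be any unitary operator. It is reduced if and
only if no nonzero $f$ satisfies $W^nf\perp\hat e$ for all $n\ge0$, that is, if and only if
$\hat e$ is cyclic for $W$. Such triples are classified by the measure $\rho$, whose support has
$\dim E_\nu$ points. Now apply \eqref{clark}.

(ii) If $s$ is an atom of neither measure, then $r_0$ and $r_1$ are defined everywhere, and the
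datum is reduced only if it is trivial. Otherwise $s=\pm1$, and $s$ is an atom of exactly one
measure $\mu_\nu$. Then $q_0(s)$, $q_1(s)$ and $e_{\nu+1}(s)$ vanish. Let $\hat e$ be the
normalization of $e_\nu(s)$. The datum is the same thing as the triple $(E_\nu,\hat e,V)$, where
$V=(r_{\nu+1}r_\nu)^{-1}$ is an isometry of $E_\nu$ onto $E_\nu\ominus\hat e$. It is reduced if and
only if $\bigcap V^nE_\nu=\{0\}$, that is, if and only if $\{V^n\hat e\}_{n\ge0}$ is an orthonormal
basis. This gives exactly one class. \qed

\subsection{Pure chains}

Polynomial compactness is the essential hypothesis in the next two lemmas. We use the Wold
decomposition \cite[Chapter I]{NF}. For an isometry $V$, the subspace $\bigcap\mathrm{ran}\,V^n$
consists of the $f$ with $\|V^{*n}f\|=\|f\|$ for all $n$, and $V$ is unitary on it. Its orthogonal
complement is $\bigoplus_{n\ge0}V^n\ker V^*$.

\begin{lem}\label{lem:pure}
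A chain is pure if and only if all its local data are reduced.
\end{lem}

\pf
Let $\Nc=\bigcap S_0^n\Hc_0$. We have $\|R_\nu^*f\|=\|f\|$ exactly when $f\perp e_\nu$. So
$\Nc\cap E_0(s)$ consists of the $f\in E_0(s)$ for which all of $r_0f,\ r_1r_0f,\dots$ are defined.
It is therefore enough to show that $A_0\Nc\subset\Nc$, since then $\Nc$ is spanned by eigenvectors
of $A_0$.

By (C1), $S_0^*A_0S_0=A_0$. Hence $S_0^*A_0f=A_0S_0^*f$ for $f$ in the range of $S_0$, and
\beq\label{onN}
S_0^{*n}A_0f=A_0S_0^{*n}f \qquad (f\in\Nc,\ n\ge0).
\eeq
Let $K$ be the compression of $I-A_0^2$ to $\Nc$, and let $Q$ be the unitary operator
$S_0^*|_\Nc$. By \eqref{onN}, $\|A_0Qf\|\le\|A_0f\|$, which means $0\le K\le K':=Q^*KQ$.

The operators $K$ and $K'$ are compact and have the same nonzero eigenvalues
$\kappa_1\ge\kappa_2\ge\cdots$. Let $\phi_j$ be corresponding orthonormal eigenvectors of $K$.
Suppose that $K'\phi_i=\kappa_i\phi_i$ for $i<j$. Then $K'$ has norm $\kappa_j$ on
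$\{\phi_1,\dots,\phi_{j-1}\}^\perp$, while $\la K'\phi_j,\phi_j\ra\ge\kappa_j$. So
$K'\phi_j=\kappa_j\phi_j$. By induction the $\phi_j$ account for all nonzero eigenvalues of $K'$,
and $K'=K$.

Consequently $\|A_0Q^nf\|=\|A_0f\|$ for all $f\in\Nc$ and $n\ge0$. By \eqref{onN},
$\|S_0^{*n}A_0f\|=\|A_0f\|$, that is, $A_0f\in\Nc$. \qed

\begin{lem}\label{lem:symbol}
Every pure chain is equivalent to the chain of exactly one $u\in\Vc$. If $J_0:\C^2\to\Hc_0$ sends
the standard basis to $e_0,R_0e_1$, then
\beq\label{recover}
\hat U(n)=J_0^*S_0^{*n}A_0J_0 \qquad(n\ge0).
\eeq
\end{lem}

\pf
The right side of \eqref{recover} is unchanged under equivalence, and it equals $\hat U(n)$ for the
chain of $u$. This proves \eqref{recover} and uniqueness.

The vectors $e_0,R_0e_1$ form an orthonormal basis of $\ker S_0^*$. By purity there is a unitary
operator $\Uc_0:\Hc_0\to\Hc$ with $\Uc_0S_0^ne_0=R^{2n}e$ and $\Uc_0S_0^nR_0e_1=R^{2n+1}e$. Then
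$\Uc_1=R^*\Uc_0R_0$ is also unitary, and $\Uc_\nu R_\nu=R\,\Uc_{\nu+1}$, $\Uc_\nu e_\nu=e$. So we
may assume that $\Hc_\nu=\Hc$, $R_\nu=R$ and $e_\nu=e$.

Since $S^*A_0S=A_0$, the operator $A_0$ is a Toeplitz operator $T_U$ with a Hermitian symbol $U$,
and $\|U\|_\infty\le1$. Let $H$ be the Hankel operator of $U$. Then
$$
I-A_0^2=T_{I-U^2}+H^*H .
$$
Both terms on the right are nonnegative, so both are compact by (C2). A compact Toeplitz operator
is zero. Hence $U^2=I$ and $U\in VMO$. The trace of $U$ is an integer-valued $VMO$ function, and so
it is constant \cite{BN}. If it were $\pm2$, then $A_0=A_1=\pm I$, contrary to (C3). Thus the trace
vanishes, and $U=u\cdot\sigma$ with $u\in\Vc$. \qed

\medskip

\noindent{\sl Proof of Theorem \ref{thm:inverse}}.
Suppose that $\Phi(u)=\Phi(u')$. The two chains are pure, so their local data are reduced. By Lemma
\ref{lem:reduced} these local data are equivalent at every $s$. By Lemma \ref{lem:local} the chains
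are equivalent, and $u=u'$ by Lemma \ref{lem:symbol}.

Given an element of $\mathcal D$, Lemma \ref{lem:reduced} provides a reduced local datum at every
$s$, with the prescribed $\Psi_s$ for $s\in\Sigma$. Lemma \ref{lem:local} assembles these into a
chain, which is pure by Lemma \ref{lem:pure}. By Lemma \ref{lem:symbol} it is equivalent to the
chain of some $u\in\Vc$, and $\Phi(u)$ is the given element.

The multiplicities are given by Lemma \ref{lem:reduced}, and \eqref{energy} follows from
\eqref{basic}. \qed

\section{Action-angle variables}\label{sec:aa}

Let $u\in\Vc$, and let $\varphi=(\varphi_0,\varphi_1)$ be a pair of real functions on $[-1,1]$. In
the chain of $u$, replace $R_{\nu+1}$ by $R_{\nu+1}e^{i\varphi_\nu(A_\nu)}$ for $\nu=0,1$. The result
is a chain with the same $A_\nu$, $e_\nu$ and $X$. In its local datum at $s$, both $r_{\nu+1}$ and
$q_\nu(s)$ are multiplied by $e^{-i\varphi_\nu(s)}$. So the local data remain reduced, and the new
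chain is equivalent to that of a map $u^\varphi\in\Vc$. By \eqref{Psi}, its Blaschke products are
\beq\label{twist}
\Psi_s^\varphi(\zeta)=e^{-i\varphi_\nu(s)}\,
\Psi_s\big(e^{-i\varphi_0(s)-i\varphi_1(s)}\zeta\big), \qquad s\in\Sigma_\nu .
\eeq
In particular, $(u^\varphi)^{\varphi'}=u^{\varphi+\varphi'}$ and $\Ec(u^\varphi)=\Ec(u)$.

If $\varphi_1=0$, then \eqref{twist} and \eqref{recover} become
\beq\label{explicit}
\Theta_s^\varphi(\zeta)=\Theta_s(e^{-i\varphi_0(s)}\zeta), \qquad
\hat U^\varphi(n)=J^*\big(e^{-i\varphi_0(A)}S^*\big)^nAJ \quad (n\ge0).
\eeq
A constant function $\varphi_0\equiv y$ thus gives the translate $u(x-y)$. The choice
$\varphi_0(s)=ts$ gives the explicit formula of G\'erard and Lenzmann.

\begin{thm}\label{thm:flow}
Let $u(t)$ be the solution of \eqref{hwm} constructed in \cite{GL26}, with
$u(0)\in H^{1/2}(\T;\Sph)$. Then $X$ does not depend on $t$, and
$$
\Theta_s(t,e^{ix})=\Theta_s(0,e^{i(x-st)}) \qquad\mbox{for all } s\in\Sigma .
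$$
\end{thm}

\pf
Define $u(t)=u(0)^\varphi$ with $\varphi=(ts,0)$. We must identify it with the flow of \cite{GL26},
which is the unique continuous extension to the energy space of the flow on rational data.

By \eqref{explicit} and strong convergence of the Lax operators, each Fourier coefficient of $u(t)$
is continuous in $(t,u(0))$. The energy is conserved, so $u(t)\in H^{1/2}$ is continuous in
$(t,u(0))$. For $n\ge1$, differentiating \eqref{explicit} at $t=0$ gives
\begin{align*}
\p_t\hat U(n)&=-i\sum_{k=0}^{n-1}J^*S^{*k}AS^{*(n-k)}AJ
=-i\sum_{k=0}^{n-1}\sum_{l\le k}\hat U(l)\hat U(n-l)\\
&=-\frac i2\sum_{l\in\mathbb Z}\big(n+|n-l|-|l|\big)\hat U(l)\hat U(n-l).
\end{align*}
Since $U^2=I$, we have $\sum_l\hat U(l)\hat U(n-l)=0$. What remains is the $n$-th Fourier
coefficient of $-\frac i2[U,|D|U]$. For $n=0$ both sides of the equation vanish, and the case $n<0$
follows by taking adjoints. By the group property, \eqref{hwm} holds at all times.

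If $u(0)$ is rational, then $\mathrm{ran}\,H^*$ has finite dimension. It is invariant under $A$ and
$S^*$, and it contains the range of $S^*AJ$. By purity, $e^{-itA}S^*$ has spectral radius less than
$1$ on it. So \eqref{explicit} is real analytic in $(t,x)$, and it is the unique classical solution.
\qed

\medskip

We call $u$ \emph{simple} if every $\Psi_s$ is constant, and we then write $\Psi_s=e^{-i\theta_s}$.
By Lemma \ref{lem:reduced}, $u$ is simple if and only if all eigenvalues of $A$ and of $\tilde A$ in
$(-1,1)$ are simple. In that case they form the sets $\Sigma_0$ and $\Sigma_1$, respectively.

For simple maps with finite $\Sigma$ the inverse of $\Phi$ can be written down. Put
$$
\gamma_s=\la P_\nu(s)q_\nu,e_\nu\ra=\sqrt{1-s^2}\,\mu_\nu(\{s\})\,e^{-i\theta_s}, \qquad s\in\Sigma_\nu .
$$
Let $\mathsf C$ be the $\Sigma\times\Sigma$ matrix with entries $\mathsf C_{s's}=\gamma_{s'}/(s-s')$
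if one of $s,s'$ is in $\Sigma_0$ and the other in $\Sigma_1$, and with all other entries zero. Let
$\gamma^\nu$ be the vector equal to $\gamma_s$ on $\Sigma_\nu$ and to zero elsewhere, and let
$\mathbf 1=(1,\dots,1)$. We claim that $\hat u_3(0)=|X|-1$ and, for $n\ge0$,
\beq\label{cauchy}
\hat w(n)=\mathbf 1\mathsf C^{2n}\gamma^1, \qquad
\overline{\hat w(-n-1)}=\mathbf 1\mathsf C^{2n}\gamma^0, \qquad
\hat u_3(n+1)=\mathbf 1\mathsf C^{2n+1}\gamma^1 .
\eeq

Indeed, $\hat u_3(0)=c_0$ is read off from \eqref{exp} at infinity. By \eqref{tilde}, the three left
sides in \eqref{cauchy} are $\la R^{*2n}q_1,e\ra$, $\la R^{*2n}q_0,e\ra$ and
$\la R^{*(2n+1)}q_1,e\ra$. Let $L_\nu$ be the span of the $E_\nu(s)$ with $|s|<1$. By \eqref{norms},
$q_\nu\in L_\nu$. So \eqref{rnu} gives $R_\nu E_{\nu+1}(\pm1)\subset E_\nu(\pm1)$, and hence
$R_\nu^*L_\nu\subset L_{\nu+1}$. For $f\in E_\nu(s)$, the adjoint of \eqref{comm} gives
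$$
(s-s')P_{\nu+1}(s')R_\nu^*f=\la f,e_\nu\ra P_{\nu+1}(s')q_{\nu+1}.
$$
Thus, in the coordinates $\la P_\nu(s)f,e_\nu\ra$ on $L_0\oplus L_1$, the operators $R_\nu^*$ are
represented by $\mathsf C$ and the vectors $q_\nu$ by $\gamma^\nu$. This proves \eqref{cauchy}. By
purity, $\mathsf C$ has spectral radius less than $1$.

\begin{thm}\label{thm:aa}
\begin{itemize}
\item[{\rm (i)}] Simple maps form a dense $G_\delta$ subset of $H^{1/2}(\T;\Sph)$.
\item[{\rm (ii)}] Let $X$ be admissible with $\sum_{s\in\Sigma_0}(1-s^2)<\infty$. Then
$\theta\mapsto u$ is a homeomorphism from the torus $\T^\Sigma$ onto the set of simple maps with this
$X$, in the topology of $H^{1/2}$. On this set
$$
\Ec=\frac12\sum_{s\in\Sigma_0}(1-s^2), \qquad
\dot\theta_s=s \ \ (s\in\Sigma_0), \qquad \dot\theta_s=0 \ \ (s\in\Sigma_1).
$$
For each $s\in\Sigma$ and each bounded tangent field $y$,
\beq\label{hamfield}
\omega(\p_{\theta_s}u,y)=ds(y),
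\eeq
where $ds(y)$ is the derivative of the eigenvalue $s$ in the direction $y$.
\item[{\rm (iii)}] Let $\Sigma=\{s_1<\dots<s_n\}$, and fix which of $\Sigma_0,\Sigma_1$ contains
$s_1$. Then $(s,\theta)\mapsto u$ is an injective real analytic immersion of
$\{-1<s_1<\dots<s_n<1\}\times\T^n$, and the pull-back of $\omega$ is
$$
\sum_{j=1}^n d\theta_j\wedge ds_j .
$$
\end{itemize}
\end{thm}

\pf
(i) Let $\mathcal O_k$ be the set of maps for which all eigenvalues of $A$ in
$I_k=[-1+1/k,1-1/k]$ are simple. By Baire's theorem and the involution \eqref{tilde}, it suffices to
show that $\mathcal O_k$ is open and dense.

For a polynomial $p$, the operator $p(A)(I-A^2)$ is norm continuous in $u\in H^{1/2}$, since $p(A)$
is strongly continuous and $H^*H$ is compact and norm continuous. Hence $f(A)$ is norm continuous
for every continuous $f$ with $f(\pm1)=0$. Suppose that $u_j\to u\in\mathcal O_k$ and that the $u_j$
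have multiple eigenvalues converging to $s\in I_k$. Choose $f$ equal to $1$ near $s$ and to $0$ at
$\pm1$ and at all other points of the spectrum of $A$. Then $f(A)$ has rank at most one, while $1$ is
a multiple eigenvalue of the operators converging to it. This is impossible, so $\mathcal O_k$ is
open.

Let $\phi_1,\phi_2$ be orthonormal eigenvectors of $A$ with the same eigenvalue $s\in(-1,1)$, and let
$h_j=H\phi_j\ne0$. Since $U\phi_j=s\phi_j+h_j$, the matrix function $\phi_1\phi_2^*$ satisfies
\beq\label{bracket}
[U,\phi_1\phi_2^*]=h_1\phi_2^*-\phi_1h_2^* .
\eeq
The first term has only negative frequencies and the second only positive ones. Neither is zero,
because nonzero Hardy functions and their conjugates are nonzero almost everywhere. So there is a
smooth Hermitian matrix function $Y$ with
$$
\la i[Y,U]\phi_1,\phi_2\ra=i\int_\T\mathrm{tr}\big(Y[U,\phi_1\phi_2^*]\big)\ne0 .
$$
By \eqref{kato}, the perturbation $e^{i\epsilon Y}Ue^{-i\epsilon Y}$ splits the eigenvalue $s$. Take
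a compact interval in $(-1,1)$ which contains $I_k$ and whose endpoints are not eigenvalues. For small
$\epsilon\neq0$, the total multiplicity in this interval is unchanged, and if $s$ lies in it the
number of distinct eigenvalues increases. Finitely many such steps lead into $\mathcal O_k$, which is
therefore dense.

(ii) By Theorem \ref{thm:inverse} the map $\theta\mapsto u$ is a bijection. If $\varphi_\nu$ is
supported on $\Sigma_\nu$, then \eqref{twist} adds $\varphi_\nu(s)$ to $\theta_s$. The operators
$e^{\pm i\varphi_\nu(A_\nu)}$ are strongly continuous on $\T^\Sigma$. So the Fourier coefficients
\eqref{recover} are continuous there, and the energy is constant. Hence the bijection is continuous
into $H^{1/2}$, and it is a homeomorphism by compactness. The formulas for $\Ec$ and $\dot\theta_s$
follow from \eqref{energy} and Theorem \ref{thm:flow}.

To prove \eqref{hamfield}, let $s\in\Sigma_0$, let $\phi$ be a unit eigenvector of $A$, and put
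$h=H\phi$ and $P=\la\cdot,\phi\ra\phi$. We differentiate \eqref{explicit} with
$\varphi_0(A)=\theta P$. For $l\ge1$ and $c\in\C^2$ we have
$\la S^{*l}AJc,\phi\ra=\hat h(-l)^*c$. Therefore
$$
\p_{\theta_s}\hat U(n)=-i\sum_{k=0}^{n-1}J^*S^{*k}PS^{*(n-k)}AJ
=-i\sum_{k=0}^{n-1}\hat\phi(k)\hat h(k-n)^*=-i\,\widehat{\phi h^*}(n)
$$
for $n\ge0$. Taking adjoints for $n<0$ and using \eqref{bracket} with $\phi_1=\phi_2=\phi$, we get
$\p_{\theta_s}U=i[U,\phi\phi^*]$. In vector form this is $\p_{\theta_s}u=-u\times g$, where
$g=\phi^*\sigma\phi\in L^1(\T;\R^3)$. Since $u\cdot y=0$,
$$
\omega(\p_{\theta_s}u,y)=\int_\T g\cdot y=\la(y\cdot\sigma)\phi,\phi\ra=ds(y),
$$
where the last step is \eqref{kato}. The involution \eqref{tilde} preserves $\omega$ and exchanges the
two indices of the chain, so the case $s\in\Sigma_1$ follows.

(iii) By \eqref{exp} and \eqref{interval}, the masses $\mu_\nu(\{s_j\})$ are rational functions of
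$s_1,\dots,s_n$. So \eqref{cauchy} shows that $u$ is real analytic in $(s,\theta,x)$. The pull-back of
$\omega$ is closed, being an average of pull-backs of the area form. Let $\beta$ be its difference
with $\sum d\theta_j\wedge ds_j$. By \eqref{hamfield}, the contraction of $\beta$ with each
$\p_{\theta_j}$ vanishes. Hence $\beta=\sum_{j<k}\beta_{jk}\,ds_j\wedge ds_k$, and closedness shows
that the $\beta_{jk}$ do not depend on $\theta$.

At $\theta=0$ all the numbers \eqref{cauchy} are real, which means that
$u(-x)=(u_1,-u_2,u_3)(x)$. The fields $\p_{s_j}u$ have the same symmetry. So
$u\cdot(\p_{s_j}u\times\p_{s_k}u)$ is odd in $x$, and $\beta_{jk}=0$. Thus the pull-back is as stated.
It is nondegenerate, so the map is an immersion. \qed

\section{Stability of traveling waves}\label{sec:stab}

Let $|v|<1$, and let $b$ be a Blaschke product of degree $m\ge1$. Consider the map defined by
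\beq\label{tw}
u_3=v, \qquad w=\sqrt{1-v^2}\;\bar b .
\eeq
Up to rotations of the sphere, these are all the profiles of nonconstant traveling waves of finite
energy. This is proved in \cite{LS} on the line, and the profile equation is conformally invariant.
We call $m$ the degree of the wave.

Let $\mathcal K_b=H^2\ominus bH^2$, where $H^2$ is the scalar Hardy space. We identify
$f\in\mathcal K_b$ with $(f,0)^\top\in\Hc$. Since $\bar bf$ has only negative frequencies, $Af=vf$. The
energy of \eqref{tw} is $m(1-v^2)/2$, and $\dim\mathcal K_b=m$. By \eqref{energy}, $v$ is the only
eigenvalue of $A$ in $(-1,1)$, and its eigenspace is $\mathcal K_b$. Theorem \ref{thm:flow} then
confirms that the solution is $u(x-vt)$.

For $u\in H^{1/2}(\T;\Sph)$, let $\mathcal T(u)$ be the set of all maps $u^\varphi$ with
$\varphi_1=0$. It contains the orbit of $u$. For \eqref{tw} it is the set of translates of $u$. Part
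(i) below is modeled on the stability of invariant tori in \cite{GG12}.

\begin{thm}\label{thm:stab}
\begin{itemize}
\item[{\rm (i)}] Let $u\in H^{1/2}(\T;\Sph)$, and suppose that all eigenvalues of $A$ in $(-1,1)$ are
simple. If $u_k(0)\to u$ in $H^{1/2}$, then the corresponding solutions satisfy
$$
\sup_{t\in\R}\mathrm{dist}_{H^{1/2}}\big(u_k(t),\mathcal T(u)\big)\to0 .
$$
In particular, traveling waves of degree one are stable up to translations.
\item[{\rm (ii)}] Let $u$ be given by \eqref{tw} with $m\ge2$. There are data $u_k(0)\to u$ in
$C^\infty$ and times $t_k$ such that $u_k(t_k)$ has no subsequence converging in $H^{1/2}$. In
particular, $u$ is unstable, even up to translations and rotations.
\end{itemize}
\end{thm}

\pf
(i) Let $t_k$ be arbitrary. After passing to a subsequence, $u_k(t_k)$ converges weakly in $H^{1/2}$
and almost everywhere to a map $u'$. It suffices to show that the convergence is strong and that
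$u'\in\mathcal T(u)$.

The matrix $M(\lambda)$ in \eqref{weyl} is conserved, because a modification of the chain with
$\varphi_1=0$ changes neither $A_0$ nor $J_0$. By strong convergence of the Lax operators, $u'$ and $u$
have the same $M$. Hence they have the same $m_0=M_{11}$ and the same $X$. By \eqref{schur1},
$$
M_{21}(\lambda)=-m_0(\lambda)\la(A_1-\lambda)^{-1}q_1,e_1\ra .
$$
So $M$ determines $\la P_1(s)q_1,e_1\ra=\sqrt{1-s^2}\,\mu_1(\{s\})\Psi_s(0)$ for $s\in\Sigma_1$. As
$\Theta_s(0)=0$ for $s\in\Sigma_0$, we conclude that $\Theta'_s(0)=\Theta_s(0)$ for all $s\in\Sigma$.
Here primes refer to $u'$.

A Blaschke product is constant if and only if its value at $0$ is unimodular. Since $d_s\le1$, it
follows that $d'_s\ge d_s$. By \eqref{energy} and weak lower semicontinuity,
$$
\Ec(u)\le\Ec(u')\le\lim_k\Ec(u_k(t_k))=\Ec(u).
$$
So the convergence is strong, and $d'_s=d_s$ for all $s$. Two Blaschke products of the same degree $0$
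or $1$ which agree at $0$ differ by a rotation of the variable. By \eqref{explicit} and Theorem
\ref{thm:inverse}, $u'\in\mathcal T(u)$.

(ii) Since $m\ge2$, there are distinct points $\zeta_1,\zeta_2$ on the unit circle with
$b(\zeta_j)=1$. The functions $k_j=(1-b)/(1-\bar\zeta_jz)$ belong to $\mathcal K_b$ and satisfy
$\la f,k_j\ra=f(\zeta_j)$ for $f\in\mathcal K_b$. In particular $k_1\perp k_2$. A direct computation
shows that $F=k_1-k_2$ satisfies
$$
S^*F=\bar\zeta_1k_1-\bar\zeta_2k_2 .
$$

The products $f\bar f'$ with $f,f'\in\mathcal K_b$ span a finite dimensional space of smooth functions,
closed under conjugation. Representing evaluation at $\zeta_1$ on this space, we obtain a smooth real
function $g$ with
$$
\int_\T gf\bar f'=\frac{f(\zeta_1)\overline{f'(\zeta_1)}}{\|k_1\|^2}=\la Qf,f'\ra
\qquad(f,f'\in\mathcal K_b),
$$
where $Q$ is the orthogonal projection onto $\C k_1$. For small $\epsilon>0$, define $u_\epsilon(0)$ by
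$u_3=v+\epsilon g$ and $w=\sqrt{1-u_3^2}\;\bar b$. Its Lax operator is
$A_\epsilon=A+\epsilon A'+O(\epsilon^2)$, and the compression of $A'$ to $\mathcal K_b$ is $Q$.

Choose $\tau>0$ with $e^{-i\tau}\bar\zeta_1=\bar\zeta_2$, and put $t_\epsilon=\tau/\epsilon$. By
\eqref{kato},
$$
e^{-it_\epsilon(A_\epsilon-v)}S^*F\longrightarrow e^{-i\tau Q}S^*F=\bar\zeta_2F .
$$
Hence $\|(e^{-it_\epsilon A_\epsilon}S^*)^nF\|\to\|F\|$ for every $n$.

By the construction of the flow, there is a unitary operator $\Uc_\epsilon$ which carries
$e^{-it_\epsilon A_\epsilon}S^*$ to $S^*$ and carries $A_\epsilon$ to the Lax operator of
$u_\epsilon(t_\epsilon)$. Put $F_\epsilon=\Uc_\epsilon F$. Then $\|S^{*n}F_\epsilon\|\to\|F\|=\|F_\epsilon\|$
for every $n$, so $F_\epsilon\to0$ weakly. On the other hand, the Hankel operator $H_\epsilon$ of
$u_\epsilon(t_\epsilon)$ satisfies
$$
\|H_\epsilon F_\epsilon\|^2=\la(I-A_\epsilon^2)F,F\ra\longrightarrow(1-v^2)\|F\|^2>0 .
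$$
If $u_\epsilon(t_\epsilon)$ converged in $H^{1/2}$ along a sequence $\epsilon\to0$, then $H_\epsilon$
would converge in norm to a compact operator, and $H_\epsilon F_\epsilon$ would tend to $0$. This is a
contradiction. The last assertion follows because the translates and rotations of $u$ form a compact
set. \qed

\section*{Conclusion}

We have parametrized the energy space of the half-wave maps equation on the circle by the spectral data
of two polynomially compact operators. The flow is linear in these coordinates, they are action-angle
variables for generic maps, and they decide the stability of every traveling wave.

The map $\Phi$ is a bijection, but we have not described the topology which it induces on $\mathcal D$.
The simple maps with $X=(r,s)$ show that this needs care. In that case \eqref{cauchy} gives
$\hat w(n)=\gamma_rp^n$ for $n\ge0$, where
$$
|p|^2=\frac{(1-s)(1+r)}{(1+s)(1-r)}, \qquad \Ec(u)=\frac{1-s^2}2 .
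$$
As $r\to s$ the set $X$ disappears, while $|p|\to1$ and the energy concentrates instead of tending to
zero. Also, the formula $\omega=\sum d\theta_j\wedge ds_j$ is proved here for finite $\Sigma$. For
infinite $\Sigma$ we have proved \eqref{hamfield} for each action.

Two extensions remain open. For Grassmannian targets the determinant identity gives one relation among
more than two compressions, so further data are needed. On the line the shift must be replaced by a
semigroup, and we do not know the analogue of the operator $R$.

\end{document}
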